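# Orthogonality and cleanness on disconnected reductive groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be an affine algebraic group with reductive identity component $G^0$, over an algebraically closed field $\mathbf k$ of any characteristic, and let $D$ be a connected component of $G$. References such as [V, 24.18] are to the parts of Lusztig's series [L1].

The orthogonality formulas of [V, §24] assume that the cuspidal local systems involved are strongly cuspidal and clean. We prove an orthogonality theorem, Theorem 3.1, which implies cleanness instead of assuming it. It says that a strongly cuspidal simple equivariant perverse sheaf $A$ on $D$ satisfies $H^*_c(D,A\otimes A')=0$ for *every* simple equivariant perverse sheaf $A'$ other than the dual of $A$. It holds with coefficients in $\bar{\mathbf Q}_\ell$, and also in $\bar{\mathbf F}_\ell$ when $\ell$ is very good for $D$. The proof uses no classification.

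Section 1 establishes a Serre duality for strongly cuspidal complexes, valid for every $\ell$. Section 2 deduces that strongly cuspidal perverse sheaves have no higher equivariant extensions. Section 3 contains the main theorem, cleanness with integral coefficients, and a proof of Mautner's cleanness conjecture [AHJR2, Conjecture 1.2]. Section 4 shows, over $\bar{\mathbf F}_q$, that admissible complexes are character sheaves; so the basis of [V, Theorem 26.5] consists of the characteristic functions of parabolic character sheaves. Section 5 removes the hypotheses from [V, 24.18] and extends that formula to $Z_{J,D}$.

For $G$ connected and coefficients in $\bar{\mathbf Q}_\ell$, cleanness and its consequences are known [L3], [Os], [L5]. The proofs go case by case and, in characteristic 2, use computer calculations. For disconnected $G$, [X, §46] treats unipotent character sheaves and certain cuspidal admissible complexes, again case by case. It may be possible to extract the general $\bar{\mathbf Q}_\ell$-statement from these results and [V, 23.4], but we know of no reference for it.

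With modular coefficients the problem was open even for connected groups. Mautner's conjecture is proved in [AHJR2] when $\ell$ does not divide the order of the Weyl group, and when all simple factors are of type $A$, $B_4$, $C_3$, $D_5$ or exceptional. An approach to the remaining classical groups is proposed in [AC].

Two ideas in Section 1 come from earlier work. The relation between Serre duality and the two direct images under a diagonal map is taken from [GY]. The use of the wonderful compactification to compare these direct images is due to Yom Din [Y], for $D$-modules on a connected group; see also [BBK]. Section 2 uses the localization method of [Qu].

*Notation.* Let $\ell$ be a prime invertible in $\mathbf k$ and let $\Lambda$ be $\bar{\mathbf Q}_\ell$ or $\bar{\mathbf F}_\ell$. We write $\mathcal D(Y)$ for the bounded constructible derived category of $\Lambda$-sheaves on $Y$, and $\mathcal D_{\mathcal G}(Y)$ for its $\mathcal G$-equivariant version. The groups of morphisms of degree $i$ are $\mathrm{Hom}^i$ and $\mathrm{Hom}^i_{\mathcal G}$. Functors are derived, Tate twists are omitted, $\mathfrak D$ is Verdier duality, and $\mathcal D^{\le0}$ refers to the perverse $t$-structure.

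Let $H$ be the derived group of $G^0$. A cocharacter $\lambda$ defines a parabolic $P_\lambda$, on whose Lie algebra its weights are $\ge0$. Let $P$ be a parabolic of $G^0$ with Levi $L$ and unipotent radical $U_P$, such that $N_DP:=D\cap N_GP$ is nonempty. Put $D'=N_DP\cap N_DL$, so that $N_DP=D'U_P$. For $A\in\mathcal D(D)$, let $\mathrm{res}_PA$ be the direct image with compact support of $A|_{N_DP}$ under $N_DP\to D'$. We call $A$ *strongly cuspidal* if $\mathrm{res}_PA=0$ for all such $P\ne G^0$.

Let $\mathcal Z$ be the identity component of the group of central elements of $G^0$ that commute with $D$. For $k\ge1$ invertible in $\mathbf k$, the group $\mathcal G=\mathcal Z\times G^0$ acts on $D$ by $(z,x):g\mapsto xz^kgx^{-1}$. A perverse sheaf or local system is *equivariant* if it is $\mathcal G$-equivariant for some $k$. When several are considered we use a common $k$.

Let $m$ be the order of the permutation of the simple roots induced by $D$. We say that $\ell$ is *very good for $D$* if it is good for $G^0$, does not divide $m$, and does not divide $a$ for any simple factor of type $A_{a-1}$. We shall use the condition

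$(*)$ either $\Lambda=\bar{\mathbf Q}_\ell$, or $\ell$ is very good for $D$.

## Contents

1. A duality for strongly cuspidal complexes.
2. Vanishing of higher extensions.
3. Cleanness.
4. Admissible complexes and character sheaves.
5. Orthogonality of characteristic functions.

## 1. A duality for strongly cuspidal complexes

**1.1.** In Sections 1 and 2 we assume that $G^0=H$ is semisimple, of dimension $n$ and with Lie algebra $\mathfrak h$. We fix opposite Borel subgroups $B=TU$ and $TU^-$. Condition $(*)$ is not needed in this section.

**Proposition 1.2.** *Let $A,A'\in\mathcal D_H(D)$, with $A$ strongly cuspidal. Then the non-equivariant groups of morphisms satisfy*
$$\dim\mathrm{Hom}^i(A',A)=\dim\mathrm{Hom}^{n-i}(A,A')\qquad(i\in\mathbf Z).$$

The proof occupies 1.3–1.7.

**1.3.** Let $p_1,p_2:D\times D\to D$ be the projections. For $K\in\mathcal D(D\times D)$ put
$$\Phi(K)=R\Gamma_c\bigl(D,\,A\otimes p_{1*}\mathcal Hom(p_2^*A',K)\bigr),\qquad \Psi(K)=R\mathrm{Hom}\bigl(A',\,p_{2!}(p_1^*A\otimes K)\bigr).$$
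Both functors have finite cohomological amplitude.

Adjunction gives a map $p_1^*p_{1*}\mathcal Hom(p_2^*A',K)\otimes p_2^*A'\to K$. Tensoring with $p_1^*A$ and applying $p_{2!}$ gives a map $\Phi(K)\otimes A'\to p_{2!}(p_1^*A\otimes K)$. We thus have a morphism of triangulated functors
$$\theta_K:\Phi(K)\to\Psi(K).$$

(a) *If $K=M\boxtimes N$, then $\theta_K$ is an isomorphism.*

Indeed, the Künneth formulas identify both sides with $R\Gamma_c(D,A\otimes M)\otimes R\mathrm{Hom}(A',N)$, and $\theta_K$ with the identity.

Define $\mu:H\times D\to D\times D$ by $\mu(h,x)=(x,hxh^{-1})$.

**Lemma 1.4.** *The map $\Psi(\mu_!\Lambda)\to\Psi(\mu_*\Lambda)$ is an isomorphism.*

We use the following properties of the wonderful compactification $\bar H$ of $H_{ad}$ [BK, §6.1]. It is a projective $H\times H$-variety containing $H_{ad}$ as an open orbit. It contains an affine space $\mathbf A^r$ which meets every orbit, and in which $T_{ad}$ is embedded by the simple roots $\alpha_1,\dots,\alpha_r$. The map $(u,u',z)\mapsto uzu'$ identifies $U\times U^-\times\mathbf A^r$ with an open subset $\Omega$, and $\Omega\cap H_{ad}=UT_{ad}U^-$.

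Put $\partial=\bar H-H_{ad}$. Define
$$j:H\times D\to\bar H\times D\times D,\qquad j(h,x)=(\bar h,x,hxh^{-1}),$$
where $\bar h$ is the image of $h$ in $H_{ad}$. Let $C=j_*\Lambda$. Since $j$ is finite over $H_{ad}\times D\times D$, the cone of $j_!\Lambda\to C$ is the restriction of $C$ to $\partial\times D\times D$. Since $\bar H$ is proper, it suffices by base change to prove:

(a) *$R\Gamma_c(D,A\otimes C_{z,y})=0$ for $z\in\partial$ and $y\in D$, where $C_{z,y}=C|_{\{z\}\times D\times\{y\}}$.*

The map $j$ is equivariant for the actions of $(a,b)\in H\times H$ given by
$$(h,x)\mapsto(ahb^{-1},bxb^{-1}),\qquad (z,x,y)\mapsto(azb^{-1},bxb^{-1},aya^{-1}).$$
So we may assume $z=(z_i)\in\mathbf A^r$. Over $\Omega$ these actions identify $j$ with the product of the identity of $U\times U^-$ and the restriction $j_T:T\times D\to\mathbf A^r\times D\times D$ of $j$. By smooth base change, $C|_{\mathbf A^r\times D\times D}=j_{T*}\Lambda$.

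Let $P\supset B$ be the parabolic whose standard Levi has simple roots $\{\alpha_i;\ z_i\ne0\}$. It is proper because $z\in\partial$. We show:

(b) *The cohomology sheaves of $C_{z,y}$ are constant on each coset $U_Px$.*

Positive roots extend to regular functions on $\mathbf A^r$. Hence the automorphisms $\mathrm{Ad}(t)$ of $U$ extend to an algebraic family of endomorphisms $\phi_{z'}$, $z'\in\mathbf A^r$, and $\phi_z(U_P)=1$. The map $j_T$ is equivariant for the actions of $u\in U$ given by
$$(t,x)\mapsto(t,ux),\qquad (z',x,y)\mapsto(z',ux,\phi_{z'}(u)y).$$
The subgroup $U_P$ preserves $\{z\}\times D\times\{y\}$ and acts on it by left translation. This proves (b).

(c) *$C_{z,y}$ is supported in $N_DP$.*

Suppose that $(z,x,y)$ lies in the closure of the image of $j_T$. Then it is the limit at $\varpi=0$ of $j_T(t,\mathbf x)$, for some points $t$ of $T$ and $\mathbf x$ of $D$ over $\mathbf k((\varpi))$. Write $t=\lambda(\varpi)t_0$, with $\lambda$ a cocharacter and $t_0\in T(\mathbf k[[\varpi]])$. Since $\bar t$ tends to $z$, we have $P_\lambda=P$. Conjugating $\mathbf x$ by $t_0$ changes $x$ by a $T$-conjugation, so we may assume $t_0=1$.

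Take a faithful $G$-module $V$, with $\lambda$-weight spaces $V_i$. The component $V_i\to V_{i'}$ of $\lambda(\varpi)\mathbf x\lambda(\varpi)^{-1}$ is $\varpi^{i'-i}$ times that of $\mathbf x$, and it has a limit. So this component of $x$ is zero for $i'<i$. Thus $x$ preserves the filtration $(V_{\ge i})$, whose stabilizer in $H$ is $P$. This proves (c).

We have $R\Gamma_c(U_Px,A)=0$ for $x\in N_DP$. Fibring $N_DP$ by its $U_P$-cosets, we see that (b) and (c) imply (a). The lemma follows.

**1.5.** Let $P\ne H$, $L$ and $D'$ be as in the Notation. Put
$$\tilde D=H\times^PN_DP,\qquad \hat D=H\times^P(N_DP/U_P).$$
The natural map $\pi:\tilde D\to D$ is proper and the natural map $\rho:\tilde D\to\hat D$ is smooth. Strong cuspidality gives $\rho_!\pi^*A=0$. We show:

(a) *If $K=(\pi\times1)_!(\rho\times1)^*K'$ with $K'\in\mathcal D(\hat D\times D)$, then $\Phi(K)=\Psi(K)=0$.*

For $\Psi$ this follows from the projection formula. For $\Phi$, properness of $\pi$ and smooth base change for $\rho$ give $p_{1*}\mathcal Hom(p_2^*A',K)=\pi_!\rho^*N$ for some $N\in\mathcal D(\hat D)$. Hence $\Phi(K)=R\Gamma_c(\hat D,\rho_!\pi^*A\otimes N)=0$.

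Let $D'_r$ be the open set of $g\in D'$ such that $1$ is not an eigenvalue of $\mathrm{Ad}(g)$ on $\mathfrak h/\mathrm{Lie}\,L$. For such $g$, the map $U_P\to gU_P$, $u\mapsto ugu^{-1}$, is étale. It is surjective because orbits of unipotent groups on affine varieties are closed. It is injective because $U_P\cap Z_G(g_s)$ is connected [I, 1.11] and has zero Lie algebra. So conjugation gives an isomorphism $U_P\times D'_r\cong D'_rU_P$.

It follows that the inverse image under $\rho$ of the open set $H\times^PD'_r\subset\hat D$ is $H\times^LD'_r$. Computing the differential shows that the restriction $e_P:H\times^LD'_r\to D$ of $\pi$ is étale.

From now on $H$ acts on $D\times D$ through the first factor only. We show:

(b) *If $K$ is an $H$-equivariant constructible sheaf on $D\times D$, then $\Phi$ and $\Psi$ vanish on $K_P:=(e_P\times1)_!(e_P\times1)^*K$.*

The sheaf $(e_P\times1)^*K$ corresponds to an $L$-equivariant sheaf on $D'_r\times D$. We regard this as $P$-equivariant through $P\to L$, and obtain a sheaf on $(H\times^PD'_r)\times D$. Let $K'$ be its extension by zero to $\hat D\times D$. Then $K_P$ has the form in (a), which proves (b).

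Let $D^\circ$ be the union of the images of the maps $e_P$, where $P$ runs over representatives of the conjugacy classes of proper parabolics with $N_DP\neq\emptyset$. It is open and $H$-stable.

(c) *$D-D^\circ$ is a finite union of $H$-orbits.*

If $g\in D$ is not isolated, it normalizes a proper parabolic and a Levi of it which contains $Z_G(g_s)^0$ [I, 2.2]. The Lie algebra of $Z_G(g_s)^0$ is the fixed space of $\mathrm{Ad}(g_s)$, so $g\in D^\circ$. Since $H$ is semisimple, the isolated elements of $D$ form finitely many $H$-orbits [I, §2]. This proves (c).

**Lemma 1.6.** *If the cohomology sheaves of $K$ are $H$-equivariant, then $\theta_K$ is an isomorphism.*

We may assume that $K$ is a sheaf. By 1.5(c) we may further assume that its stalks vanish either outside $O\times D$, for a single orbit $O$, or outside $D^\circ\times D$.

In the first case, $K|_{O\times D}$ corresponds to a sheaf on $D$ with an action of the finite group of components of the stabilizer of a point of $O$. Such a sheaf has a finite filtration with quotients $V\otimes N$, where $V$ is a simple representation of this group and $N$ is a sheaf on $D$. So $K$ is an iterated extension of external products, and 1.3(a) applies.

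In the second case, the adjunction map $\bigoplus_PK_P\to K$ is surjective. Its kernel $K_1$ is again an equivariant sheaf vanishing outside $D^\circ\times D$. By 1.5(b), $\Phi(K)\cong\Phi(K_1)[1]$. Repeating this, we find for every $s$ a sheaf $K_s$ with $\Phi(K)\cong\Phi(K_s)[s]$. Since $\Phi$ has finite amplitude, $\Phi(K)=0$. In the same way $\Psi(K)=0$. The lemma follows.

**1.7.** We prove Proposition 1.2. The map $\mu$ is equivariant if $b\in H$ acts on its source by $(h,x)\mapsto(hb^{-1},bxb^{-1})$. So Lemmas 1.4 and 1.6 give
$$\Phi(\mu_*\Lambda)\cong\Psi(\mu_*\Lambda)\cong\Psi(\mu_!\Lambda).$$
Let $q_i=p_i\mu$. Each $q_i$ is a trivial fibration with fibre $H$, and $q_1^*\cong q_2^*$ on $\mathcal D_H(D)$. Therefore
$$p_{1*}\mathcal Hom(p_2^*A',\mu_*\Lambda)\cong\mathfrak DA'[-2n]\otimes R\Gamma(H),\qquad p_{2!}(p_1^*A\otimes\mu_!\Lambda)\cong A\otimes R\Gamma_c(H).$$
We obtain

(a) $R\Gamma_c(D,A\otimes\mathfrak DA')[-2n]\otimes R\Gamma(H)\cong R\mathrm{Hom}(A',A)\otimes R\Gamma_c(H)$.

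The fibration $H\to H/B$ shows that the top nonzero degree of $H^*(H,\Lambda)$ is $n$. As $H^*(H,\Lambda)$ is a finite-dimensional connected graded Hopf algebra, its Betti numbers are symmetric. With Poincaré duality this gives $R\Gamma_c(H)\cong R\Gamma(H)[-n]$.

Now take Poincaré polynomials in (a) and cancel that of $H$. Since $H^i_c(D,A\otimes\mathfrak DA')$ is dual to $\mathrm{Hom}^{-i}(A,A')$, the proposition follows.

## 2. Vanishing of higher extensions

**Proposition 2.1.** *Assume that $G^0=H$ is semisimple and that $(*)$ holds. Let $A,A'$ be $H$-equivariant perverse sheaves on $D$, with $A$ strongly cuspidal. Then*
$$\mathrm{Hom}^i_H(A,A')=\mathrm{Hom}^i_H(A',A)=0\qquad(i\ne0).$$

In particular, $A$ is both projective and injective among $H$-equivariant perverse sheaves. The proof occupies 2.2–2.5.

**2.2.** A very good prime is not a torsion prime for $H$. We use the following facts about a very good $\ell$.

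(a) *For any closed subsystem $\Sigma$ of the root system, $X^*(T)/\mathbf Z\Sigma$ has no $\ell$-torsion.* See [SS, I, §4].

(b) *The centralizer in $H$ of an elementary abelian $\ell$-subgroup is connected.* See [St, 2.28].

(c) *The map $H^*_T(\mathrm{pt},\Lambda)\to H^*(H/T,\Lambda)$ is surjective.* See [De]. For $\Lambda=\bar{\mathbf Q}_\ell$ this holds for every $\ell$.

Let $\mathfrak t=X_*(T)\otimes\Lambda$. We identify $R=H_T^*(\mathrm{pt},\Lambda)$ with the ring of polynomial functions on $\mathfrak t$. For $\xi\in\mathfrak t-\{0\}$, let $E\subset T$ be the intersection of the kernels of the characters $\chi$ with $\chi(\xi)=0$. The character group of $E$ is a nonzero subgroup of the additive group $\Lambda$. So $E\ne1$; it is a torus if $\Lambda=\bar{\mathbf Q}_\ell$ and an elementary abelian $\ell$-group otherwise. Let $D^E$ be its fixed point set in $D$.

**Lemma 2.3.** *If $D^E\ne\emptyset$, then $D^E=N_DP\cap N_DL$ for some parabolic $P\ne H$ with Levi $L\supset T$.*

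Let $g\in D^E$ and $L=Z_H(E)$. Then $D^E=gL$, and $g$ normalizes $L$. We show that $E$ lies in a torus $T_1\subset T$ which is centralized by $g$ and by $L$.

If $E$ is a torus, take $T_1=E$. Otherwise $L$ is connected by 2.2(b), and by 2.2(a) $E$ lies in the identity component $T_0$ of the centre of $L$. The element $g^m$ acts on $H$ as conjugation by an element of $H$. That element centralizes $E$, hence lies in $L$. So $g^m$ centralizes $T_0$. Let $T_1$ be the image of
$$T_0\to T_0,\qquad t\mapsto\prod_{i=0}^{m-1}g^itg^{-i}.$$
This torus is centralized by $g$. It contains the $m$-th powers of the elements of $E$, hence contains $E$.

It follows that $L=Z_H(T_1)$. Choose a cocharacter $\lambda$ of $T_1$ with centralizer $L$ in $H$. Then $P=P_\lambda$ is proper, since $T_1\neq1$ and $H$ is semisimple, and it is normalized by $g$. This proves the lemma.

**2.4.** Let $Y$ be a $T$-variety and $M\in\mathcal D_T(Y)$. A homogeneous $f\in R$ defines a morphism $M\to M[\deg f]$. Let $V(M)\subset\mathfrak t$ be the common zero set of those $f$ for which this morphism is zero.

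The set $V(M)$ does not grow under inverse image or direct image with compact support. In a distinguished triangle, the set attached to one vertex lies in the union of the other two. We show:

(a) *If $Y\subset D-D^E$ is locally closed and $T$-stable, then $\xi\notin V(M)$ for all $M\in\mathcal D_T(Y)$.*

Choose generators $f_i$ of the coordinate ring of $D$ which are $T$-eigenvectors, of weights $\chi_i$. At any point of $Y$, some $f_i$ with $\chi_i(\xi)\ne0$ is nonzero. Where $f_i$ is invertible, the equivariant line bundle defined by $\chi_i$ is trivial, so $\chi_i\in R$ acts by zero. A finite partition of $Y$ now gives (a).

(b) *$V(A)\subset\{0\}$.*

Let $\xi\ne0$. By (a) it suffices to show that $\xi\notin V(A|_{D^E})$. We may assume $D^E\neq\emptyset$. Let $P$ be as in Lemma 2.3, and let $r:N_DP\to D^E$ be the projection. There is a distinguished triangle
$$r_!(A|_{N_DP-D^E})\to r_!(A|_{N_DP})\to A|_{D^E}\to$$
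in $\mathcal D_T(D^E)$. Its middle term is $\mathrm{res}_PA=0$. By (a), $\xi$ is not in the set attached to its first term. This proves (b).

**2.5.** We prove Proposition 2.1. Let $(M,N)$ be $(A,A')$ or $(A',A)$.

The $R$-module $\mathrm{Hom}^*_T(M,N)$ is finitely generated. By 2.4(b) it is killed by an ideal of finite codimension, so it is finite-dimensional. We have
$$\mathrm{Hom}_T^*(M,N)=\mathrm{Hom}_H^*(M,N\otimes R\Gamma(H/T)).$$
By 2.2(c) and the Leray–Hirsch argument, $\Lambda$ is a direct summand of $R\Gamma(H/T)$ in $\mathcal D_H(\mathrm{pt})$. Hence $\mathrm{Hom}^*_H(M,N)$ is finite-dimensional.

Suppose it is nonzero, and let $t$ be its top degree. In the spectral sequence
$$E_2^{a,b}=\mathrm{Hom}_H^a(M,N)\otimes H^b(H,\Lambda)\Longrightarrow\mathrm{Hom}^{a+b}(M,N),$$
the corner term $E_2^{t,n}\ne0$ survives. So $\mathrm{Hom}^{t+n}(M,N)\ne0$, and Proposition 1.2 gives $\mathrm{Hom}^{-t}(N,M)\ne0$. Perverse sheaves have no morphisms of negative degree. Hence $t\le0$, and the proposition follows.

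## 3. Cleanness

We return to an arbitrary reductive $G$.

**Theorem 3.1.** *Assume $(*)$. Let $A,A'$ be simple equivariant perverse sheaves on $D$, with $A$ strongly cuspidal.*

(a) *If $A'\not\cong A$, then for all $i$ we have*
$$\mathrm{Hom}^i_{\mathcal G}(A,A')=\mathrm{Hom}^i_{\mathcal G}(A',A)=0,\qquad H^i_c(D,A\otimes\mathfrak DA')=0.$$

(b) *$A$ is clean: its stalks vanish outside a single $\mathcal G$-orbit.*

Some condition on $\ell$ is necessary. For $G=SL_2$ and $\Lambda=\bar{\mathbf F}_2$, the intersection complex of the regular unipotent class is strongly cuspidal but not clean; compare [AHJR2, §1].

**3.2.** We prove Theorem 3.1. Let $X\subset D$ be an $H$-coset. Choose $g\in X$ such that $\sigma=\mathrm{Ad}(g)|_H$ preserves a pinning. Then $\sigma$ has order $m$, and $hg\mapsto h\sigma$ identifies $X$ with a component of $H\rtimes\langle\sigma\rangle$. So Section 2 applies to $X$.

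The group $\mathcal G$ acts transitively on $D/H$, by [I, 1.3]. Let $\mathcal G_0$ be the reduced stabilizer of $X$. The map $\mathcal G\times^{\mathcal G_0}X\to D$ is a universal homeomorphism. Hence
$$M\mapsto M_X=M|_X[-\dim D/H]$$
is an equivalence $\mathcal D_{\mathcal G}(D)\to\mathcal D_{\mathcal G_0}(X)$ which preserves perversity. The groups $G^0$ and $H$ have the same unipotent radicals of parabolics, so $A_X$ is strongly cuspidal.

Let $V=\mathrm{Hom}_H(A_X,A'_X)$. Proposition 2.1 and the Hochschild–Serre spectral sequence give
$$\mathrm{Hom}_{\mathcal G}^*(A,A')=H^*_{\mathcal G_0/H}(\mathrm{pt},V).$$
The group $\mathcal G_0/H$ is a closed subgroup of the torus $\mathcal G/H$, and it acts on $V$ through its finite abelian group of components. If $A'\not\cong A$, then $V$ has no nonzero invariant vector. By commutativity, all its composition factors are then nontrivial characters, and these have no cohomology. Thus $\mathrm{Hom}^*_{\mathcal G}(A,A')=0$. The same argument applies to $(A',A)$.

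Since $\mathcal G$ is connected, the lowest nonzero degree of $\mathrm{Hom}^*(A,A')$, if there were one, would survive in $\mathrm{Hom}_{\mathcal G}^*(A,A')$. So $\mathrm{Hom}^*(A,A')=0$, and by duality $H_c^*(D,A\otimes\mathfrak DA')=0$. This proves (a).

Let $i:Y\to D$ be the inclusion of a closed $\mathcal G$-stable proper subset of the support of $A$. No composition factor of a perverse cohomology sheaf of $i_*i^*A$ is isomorphic to $A$. By (a),
$$\mathrm{Hom}_{\mathcal G}(i^*A,i^*A)=\mathrm{Hom}_{\mathcal G}(A,i_*i^*A)=0,$$
so $i^*A=0$. Thus $A$ vanishes on every orbit which is not dense in its support. This proves (b).

**3.3.** Let $P,L,D'$ be as in the Notation, and let $P^-$ be opposite to $P$ with Levi $L$. Choose a central cocharacter of $L$ defining $P$, and sum its translates under the finite cyclic group through which $D'$ acts on the centre of $L$. This gives a cocharacter $\lambda$ which commutes with $D'$ and satisfies $P_\lambda=P$.

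For the conjugation action of $\lambda$ on $D$, the fixed, attracting and repelling sets are $D'$, $N_DP$ and $N_DP^-$. Braden's theorem [Br, Theorem 1], which identifies the two hyperbolic restrictions of an equivariant complex, therefore gives

(a) $\mathrm{res}_PM\cong\mathfrak D\,\mathrm{res}_{P^-}\mathfrak DM$ for $M\in\mathcal D_{G^0}(D)$.

**Theorem 3.4.** *Let $S\subset D$ be an isolated stratum and $j:S\to\bar S$ the inclusion. Let $\mathcal E$ be an equivariant $\bar{\mathbf Q}_\ell$-local system on $S$ which is cuspidal in the sense of* [I, §6].

(a) *$\mathcal E$ is strongly cuspidal and clean.*

(b) *Assume that $\ell$ is very good for $D$. Let $\mathbf O$ be the ring of integers of a finite extension of $\mathbf Q_\ell$, and let $\mathcal E_{\mathbf O}$ be an equivariant $\mathbf O$-lattice in $\mathcal E$. Then $j_!\mathcal E_{\mathbf O}\to j_*\mathcal E_{\mathbf O}$ is an isomorphism, and $H^*_c(S\cap gU_P,\mathcal E_{\mathbf O})=0$ for every parabolic $P\ne G^0$ and every $g\in N_DP$.*

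We prove (a). We may assume that $\mathcal E$ is irreducible. Let $A=j_{!*}\mathcal E[\dim S]$ and $P\ne G^0$. By [V, 23.1(a), 23.3(a)], both $\mathrm{res}_PA$ and $\mathrm{res}_{P^-}\mathfrak DA$ lie in $\mathcal D^{\le-1}$. By 3.3(a), $\mathrm{res}_PA$ lies in $\mathcal D^{\le-1}\cap\mathcal D^{\ge1}=0$. Now apply Theorem 3.1(b).

We prove (b); the passage to characteristic $\ell$ follows [AHJR1, Proposition 2.22]. Recall from [V, 23.2] that $\bar S$ is a finite union of $\mathcal G$-orbits $S_1$, that the cosets $gU_P\subset N_DP$ meeting $\bar S$ form finitely many $\mathcal Z\times L$-orbits $\eta$, and that
$$2\dim(S_1\cap gU_P)\le\dim S_1-\dim\eta\qquad(gU_P\in\eta).$$
Let $M$ be an equivariant perverse $\bar{\mathbf F}_\ell$-sheaf supported in $\bar S$. The inequality gives $H^i_c(gU_P,M)=0$ for $i>-\dim\eta$, so $\mathrm{res}_PM\in\mathcal D^{\le0}$. By 3.3(a), $\mathrm{res}_PM$ is perverse. Thus $\mathrm{res}_P$ is exact on such $M$.

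Let $A_{\mathbf O}=j_{!*}\mathcal E_{\mathbf O}[\dim S]$ and $\bar A=A_{\mathbf O}\otimes^L_{\mathbf O}\bar{\mathbf F}_\ell$. The perverse sheaf $A_{\mathbf O}$ is torsion-free, so $\bar A$ is perverse, and $\bar A|_{\bar S-S}\in\mathcal D^{\le-1}$; see [Ju, §2].

Let $P\ne G^0$. By (a), the stalks of $\mathrm{res}_PA_{\mathbf O}$ are torsion. Hence all stalks of the perverse sheaf $\mathrm{res}_P\bar A$ have Euler characteristic zero. Looking at a general point of its support, we see that $\mathrm{res}_P\bar A=0$. By exactness, all composition factors of $\bar A$ are strongly cuspidal. By 3.3(a), so are their duals.

By Theorem 3.1(a), $\bar A=\bar A_1\oplus\bar A_2$, where the composition factors of $\bar A_1$ have support $\bar S$, and $\bar A_2$ is supported in $\bar S-S$. The condition $\bar A|_{\bar S-S}\in\mathcal D^{\le-1}$ forces $\bar A_2=0$. By Theorem 3.1(b), both the $*$-restriction and the $!$-restriction of $\bar A$ to $\bar S-S$ are zero.

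Nakayama's lemma gives the same vanishing for $A_{\mathbf O}$, and also gives $\mathrm{res}_PA_{\mathbf O}=0$. This proves (b).

**Corollary 3.5** (Mautner's conjecture). *Let $G$ be a connected complex reductive group with centre $Z$. Let $\ell$ be a good prime not dividing $|Z/Z^0|$. Let $(O,\mathcal E)$ be a cuspidal pair on the nilpotent cone, with coefficients of characteristic $0$, and let $\bar{\mathcal E}$ be the reduction of $\mathcal E$ modulo $\ell$. Then $IC(\bar O,\bar{\mathcal E})$ has zero stalks outside $O$.*

Pull $\mathcal E$ back to the simply connected cover of $H$. It is an external product of cuspidal local systems for the simple factors. On a factor $SL_a$, the centre acts by a character of order $a$ [L2, 10.3]. This action factors through $Z/Z^0$, so $\ell\nmid a$. Hence $\ell$ is very good for $H$.

The exponential map identifies $(O,\mathcal E)$ with a cuspidal local system on a unipotent class of $H$. Theorem 3.4(b), reduced modulo $\ell$, gives $j_!\bar{\mathcal E}=j_*\bar{\mathcal E}$. The comparison between the étale and classical topologies [BBD, 6.1.2] completes the proof.

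As a consequence, [AHJR2, Theorem 1.6] holds unconditionally. That theorem classifies the supercuspidal pairs and gives the orthogonal decomposition of the equivariant derived category of the nilpotent cone.

## 4. Admissible complexes and character sheaves

In Sections 4 and 5 we take $\mathbf k=\bar{\mathbf F}_q$ and $\Lambda=\bar{\mathbf Q}_\ell$.

**Proposition 4.1.** *A simple perverse sheaf on $D$ is admissible if and only if it is a character sheaf. Consequently the admissible simple perverse sheaves on $Z_{J,D}$, defined in* [V, 26.3]*, are exactly the parabolic character sheaves.*

The proof is in 4.3. We first record a variant of a fact about Mellin transforms from [GL]. A *Kummer system* on a torus is a tame local system of rank $1$ and finite order.

**Lemma 4.2.** *Let $M\ne0$ be a complex on a torus $T$, with $F^*M\cong M$ for some Frobenius map $F$. Then $H^*_c(T,M\otimes\mathcal L)\ne0$ for some Kummer system $\mathcal L$.*

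Write $T=\mathbf G_m\times T'$. Suppose the lemma is known for $\mathbf G_m$. Apply it to a fibre of $T\to T'$ on which $M$ is nonzero. We get a Kummer system on $\mathbf G_m$ whose tensor product with $M$ has nonzero direct image with compact support on $T'$. This direct image is stable under a power of $F$, and we conclude by induction on the rank.

So let $T=\mathbf G_m$, and suppose that all the groups in question vanish. Let $N$ run over the composition factors of the perverse cohomology sheaves of $M$. Choose $\mathcal L$ so that no $N\otimes\mathcal L$ is a shifted constant sheaf. Then each $H_c^*(T,N\otimes\mathcal L)$ is concentrated in degree $0$, and therefore must vanish.

By the Grothendieck–Ogg–Shafarevich formula, each $N$ is a shifted tame local system, necessarily of rank $1$. These finitely many local systems are permuted by $F^*$, which raises each to the same power of $q$. So they have finite order.

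The top cohomology sheaf of $M$ therefore has a quotient $\mathcal L_1^{-1}$, with $\mathcal L_1$ a Kummer system. The top-degree term of $H_c^*(T,M\otimes\mathcal L_1)$ is then nonzero, a contradiction.

**4.3.** We prove Proposition 4.1. Character sheaves are admissible, and induction takes them to direct sums of character sheaves [VI, §30]. Every admissible sheaf is a direct summand of one induced from a cuspidal admissible sheaf [V, 27.2]. Cuspidal admissible sheaves are stable under $\mathfrak D$. So, for the first assertion, it suffices to show that $\mathfrak DA$ is a character sheaf when $A$ is cuspidal admissible.

Fix a Borel subgroup $B=TU$ of $G^0$, and $d\in D$ normalizing $B$ and $T$. Choose $x\in D$ with $A_x\ne0$. As in [MV], we use the Springer map $\{(u,B');u\in U_{B'}\}\to G^0$. The direct image of $\Lambda$ under this map has a shifted skyscraper sheaf at $1$ as a direct summand. Hence the inverse image of $A$ under $(u,B')\mapsto xu$ has nonzero cohomology with compact support. So $H_c^*(xU_{B'},A)\ne0$ for some $B'$. After conjugating $x$ we may take $B'=B$.

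Let $D_w=U\dot wdTU$ be the Bruhat cell containing $x$. Define $\nu:D_w\to T$ by $u\dot wdtu'\mapsto t$. The fibre through $x$ is $UxU$. Conjugation by $U$ acts transitively, with connected stabilizers, on the affine space $UxU/U$. Therefore $H_c^*(UxU,A)\ne0$, and $M=\nu_!A$ is nonzero.

The local system defining $A$ has finite monodromy, so $M$ is stable under some Frobenius map. By Lemma 4.2 there is a Kummer system $\mathcal L$ with
$$V:=H_c^*(D_w,A\otimes\nu^*\mathcal L)\neq0.$$

The complex $M$ is equivariant under translation by $\tau(s)=\mathrm{Ad}(\dot wd)^{-1}(s)s^{-1}$, for $s\in T$. Pull $M\otimes\mathcal L$ back along $(s,t)\mapsto\tau(s)t$ and take the direct image with compact support under the first projection. This gives $V\otimes\Lambda\cong V\otimes\tau^*\mathcal L$. So $\tau^*\mathcal L$ is trivial.

This is the condition under which $\nu^*\mathcal L$ defines a local system on $G^0\times^BD_w$, whose direct image with compact support on $D$ is the complex $K=K_D^{w,\mathcal L}$ of [VI, 28.5–28.14]. There is a spectral sequence
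$$H^*(G^0/B)\otimes V\Longrightarrow H_c^*(D,A\otimes K),$$
and its top corner survives. Hence $H_c^*(D,A\otimes A')\ne0$ for some composition factor $A'$ of a perverse cohomology sheaf of $K$.

By definition $A'$ is a character sheaf, and it is equivariant by [VI, 28.15]. Theorems 3.4(a) and 3.1(a) give $A'\cong\mathfrak DA$. This proves the first assertion.

The parabolic character sheaves are obtained by the construction of [V, 26.3], with character sheaves in place of admissible sheaves [L4, §4]. The second assertion follows.

## 5. Orthogonality of characteristic functions

**5.1.** Let $F$ be the Frobenius map of an $\mathbf F_q$-structure on $G$, with $F(D)=D$. Let $J$ be an $F$-stable set of simple reflections. For functions on $Z_{J,D}^F$ put
$$(f,f')=|G^{0F}|^{-1}\sum_{z\in Z_{J,D}^F}f(z)f'(z).$$
When $J$ consists of all simple reflections, $Z_{J,D}=D$.

Let $\mathcal A_J$ be the set of isomorphism classes of $F$-stable parabolic character sheaves on $Z_{J,D}$. For $K\in\mathcal A_J$ choose $\alpha:F^*K\cong K$, and let $\chi_K$ be the characteristic function. Let $\check K=\mathfrak DK$, equipped with the isomorphism which is the transpose inverse of $\alpha$ on the underlying local system.

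Each $K$ is attached to a piece ${}^{\mathbf t}Z_{J,D}$, namely the one which meets its support in a dense subset. Let $\chi'_K$ be the function equal to $\chi_K$ on this piece and to $0$ elsewhere. When $Z_{J,D}=D$, we have $\chi'_K=\chi_K$.

**Theorem 5.2.** *There is no restriction on $G$, $D$ or $q$ in the following statements.*

(a) *For $K,K'\in\mathcal A_J$ we have $(\chi'_K,\chi'_{K'})=0$ if $K'\not\cong\check K$, and*
$$(\chi'_K,\chi'_{\check K})=q^{\dim\operatorname{supp}K-\dim G}.$$

(b) *The functions $\chi_K$, $K\in\mathcal A_J$, form a basis of the space of $G^{0F}$-invariant functions on $Z_{J,D}^F$. Every such function $f$ satisfies*
$$f=\sum_{K\in\mathcal A_J}q^{\dim G-\dim\operatorname{supp}K}\,(f,\chi'_{\check K})\,\chi'_K.$$

By Proposition 4.1, $\mathcal A_J$ is the set of $F$-stable admissible simple perverse sheaves.

Assume first that $Z_{J,D}=D$. Let $K,K'$ come from cuspidal data $(L,S,\mathcal E)$ and $(L',S',\mathcal E')$. Proposition 24.18 of [V] gives the two values $0$ and $q^{\dim S-\dim L}$, provided that $\check{\mathcal E}$ and $\mathcal E'$ are strongly cuspidal and clean. This proviso holds by Theorem 3.4(a), applied to $N_GL$ and $N_GL'$. Since $\dim\operatorname{supp}K=\dim G-\dim L+\dim S$, we obtain (a) in this case.

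In general, functions attached to different pieces have disjoint supports. So let $K,K'$ be attached to the same piece, which is $F$-stable. By [V, 26.3, 26.5] there are $F$-stable parabolics $Q,Q'$ with a common $F$-stable Levi $L$, a component $C$ of $N_GL$, and an iterated affine space bundle
$${}^{\mathbf t}Z_{J,D}\to G^0\times^{Q\cap Q'}C.$$
Let $a$ be the dimension of its fibres and let $u=\dim U_{Q\cap Q'}$.

The sheaves $K,K'$ correspond to admissible sheaves $A,A'$ on $C$. Up to a common sign, $\chi'_K$ and $\chi'_{K'}$ are the inverse images of the functions defined by $\chi_A$ and $\chi_{A'}$. The group $Q\cap Q'$ is connected and has $q^u|L^F|$ rational points. Hence
$$(\chi'_K,\chi'_{K'})=q^{a-u}|L^F|^{-1}\sum_{c\in C^F}\chi_A(c)\chi_{A'}(c).$$
We also have
$$\dim\operatorname{supp}K=a-u+\dim G-\dim L+\dim\operatorname{supp}A.$$
The case already treated, applied to $C$, now gives (a).

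Theorem 26.5 of [V] and its proof show that both the $\chi_K$ and the $\chi'_K$ form bases when $K$ runs over the $F$-stable admissible sheaves. So (b) follows from (a).

**5.3.** Theorem 3.4(a) also removes the hypotheses of strong cuspidality and cleanness from [V, 24.4, 24.6, 24.15, 24.16, 24.20]. In particular, the orthogonality relations for generalized Green functions hold for all cuspidal local systems, on every component of $G$ and in every characteristic.
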